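\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lle}{\preccurlyeq}

\begin{document}

\title{Ternary Epstein zeta-functions, theta sums, and decoupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Epstein zeta-function of an arbitrary real positive-definite ternary quadratic form is shown to be $O(|t|^{19/40+\eps})$ on the critical line. This improves Blomer's exponent $1/2$, which is of Weyl strength, and gives a new sup-norm bound for degenerate Eisenstein series on ${\rm GL}(3)$. The proof rests on a weighted fortieth moment of theta sums over the Jacobi group.
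\end{abstract}

\maketitle

\section{Introduction}

Let $Q(\mathbf x)=\mathbf x^\top Z\mathbf x$ be a positive-definite quadratic form with real coefficients in $k\ge 2$ variables, and let
$$E(Z,s)=\sum_{\mathbf x\in\Z^k\setminus\{0\}}Q(\mathbf x)^{-ks/2}$$
be its Epstein zeta-function. In this normalization the functional equation relates $E(Z,s)$ to $E(Z^{-1},1-s)$, and the analytic conductor at $s=1/2+it$ is $(1+|t|)^k$. As a function of $Z$ it is a degenerate Eisenstein series on ${\rm GL}(k)$. A bound on the critical line is therefore both a subconvexity bound and a sup-norm bound.

\subsection{Subconvexity}
Blomer \cite[Theorem 1]{Bl} proved, locally uniformly in $Z$, that
$$E(Z,1/2+it)\ll(1+|t|)^{k/4-\delta_k+\eps},\qquad \delta_2=\tfrac16,\quad\delta_3=\tfrac14,\quad\delta_k=\tfrac12\ \ (k\ge4).$$
He showed that the exponent is sharp for $k\ge4$, and suggested that $\delta_k=1/2$ may be admissible for all $k$. The binary case was studied further by Nordentoft \cite{No} and, in mean square, in \cite{KKL,BaH}. For $k=3$, Kelmer, Kontorovich and Lutsko \cite{KKL} obtained the expected exponent $1/4$ in mean square. The pointwise exponent $1/2$ comes from G\"otze's estimates for theta series \cite{Go}. It corresponds to the sixth root of the conductor, and it is still the bound quoted in the recent paper \cite{BHMM}. We go below it for every ternary form.

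\begin{theorem}\label{thm1}
Let $k=3$ and $\eps>0$. Then
$$E(Z,1/2+it)\ll(1+|t|)^{\frac{19}{40}+\eps},$$
uniformly for $Z$ in any compact set of positive-definite matrices. Thus $\delta_3=11/40$ is admissible.
\end{theorem}

No rationality or diophantine condition is imposed on $Z$. The expected exponent $1/4$ remains open.

\subsection{Sup-norms of Eisenstein series}
For $z\in{\rm SL}_3(\R)$, the function $E(z^\top z,1/2+it)$ is a Laplace eigenfunction with eigenvalue $\lambda(t)\asymp1+t^2$. Theorem \ref{thm1} can therefore be restated as follows.

\begin{cor}
If $\Omega\subseteq{\rm SL}_3(\Z)\backslash{\rm SL}_3(\R)/{\rm SO}(3)$ is compact, then
$$\|E(\cdot,1/2+it)|_\Omega\|_\infty\ll_{\Omega,\eps}\lambda(t)^{19/80+\eps}.$$
\end{cor}

\subsection{The method}
As in the Bombieri--Iwaniec method \cite{BI,Bo}, we cut the Dirichlet series into short pieces and estimate a high moment. Here all pieces are values of essentially one function on a $27$-dimensional homogeneous space. This function is a theta sum whose test function has the cubic phase $\tau(y_1^2+y_2^2)$, and we take the moment over the whole space. Locally the theta sum looks like an exponential sum with $22$ polynomial phases, whose critical decoupling exponent is $40$. Two things obstruct square-root cancellation in $L^{40}$. Mass may concentrate on planes $\tau={\rm const}$, which we handle by letting the shape of the pieces change during the iteration. Theta sums are also large in the cusps, which we handle by a weight and a threshold.

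We prove the decoupling inequality that we need. Its proof borrows the broad--narrow dichotomy of \cite{BG}, the ball inflation of \cite{BDG}, the use of leading monomials from \cite{GZ,GZK}, and an iteration in the style of \cite{PS}. Over $\mathbb C$, our polynomials form one of the Arkhipov--Chubarikov--Karatsuba systems whose split real forms are treated in \cite{GZK}. The way in which several scales are combined in Lemma \ref{broad} is modelled on the multislicing of B\'enard and He \cite{BeH}.

Throughout, $\eps$ is small, $t$ is large in terms of $\eps$, and $e(x)=e^{2\pi ix}$. We write $A\lle B$ for $A\ll t^{O(\eps)}B$, and we put
$$R=t^\eps,\qquad F=t^{1/3}.$$

\section{Proof of Theorem \ref{thm1}}

By the approximate functional equation \cite[(2.2)]{Bl}, after conjugating and rescaling $t$, it suffices to prove
\begin{equation}\label{goal}
\mathcal S:=\sum_{x\in L}V(|x|/K)\,e(t\log|x|)\lle K^{3/2}t^{19/40}\qquad(K\le t^{1/2+\eps}).
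\end{equation}
Here $L=z\Z^3$ with $z$ in a compact subset of ${\rm GL}_3(\R)$, and $V$ is supported in $[1,2]$ with $V^{(j)}\ll_j1$. For $K\le t^{3/10}$ the trivial bound suffices.

\subsection{The case $t^{3/10}\le K\le t^{37/100}$}
In this range we use van der Corput's method in several variables, as M\"uller and Guo did for lattice point problems (see \cite{Gu}).

We claim that the Hessian of $\partial_a\partial_b\log|x|$ is indefinite for all non-zero $a,b,x\in\R^3$. By symmetry let $x=(1,0,0)$. Write $a=(a_0,a')$ and $b=(b_0,b')$. The quartic Taylor term of $\log|(1+r,y)|$ is $-\frac14(r^4-6r^2|y|^2+|y|^4)$, so the Hessian is proportional to
$$3(a_0b_0-a'\cdot b')r^2-6r(a_0b'+b_0a')\cdot y+(a'\cdot b'-3a_0b_0)|y|^2+2(a'\cdot y)(b'\cdot y).$$
Adding the coefficient of $r^2$ to the two eigenvalues of the part in $y$ gives $-a'\cdot b'\pm|a'||b'|$. These have opposite signs if $a',b'$ are independent. Otherwise $x,a,b$ lie in a plane, which we identify with $\mathbb C$, and there the form is $3\Re(ab\zeta^2)$. This proves the claim.

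Put $D=(K^4/t)^{1/6}$. Two Weyl differencing steps give
$$|K^{-3}\mathcal S|^4\ll D^{-4}+D^{-6}\sum_{0<|a|\ll D^{2/3}}\ \sum_{0<|b|\ll D^{4/3}}K^{-3}|\mathcal S(a,b)|,$$
where $a,b\in L$. The sum $\mathcal S(a,b)$ has a smooth weight and phase $B\phi(x/K)$, where $B=t|a||b|K^{-2}$ and $\phi=\partial_{a/|a|}\partial_{b/|b|}\log|x|+o(1)$ in $C^\infty$. By the claim and compactness, it splits smoothly into $O(1)$ sums, in each of which the Hessian of $\phi$ is uniformly non-degenerate along a plane spanned by bounded vectors of $L$. On each of the $O(K)$ relevant cosets of this plane, Poisson summation and stationary phase give the bound $(1+B/K)^2K^2/B$. Hence $K^{-3}\mathcal S(a,b)\ll B/K^2+1/B$, and
$$|K^{-3}\mathcal S|^4\ll D^{-4}+tD^2K^{-4}+K^2t^{-1}D^{-2}\ll D^{-4},$$
since $K\le t^{2/5}$. Thus $\mathcal S\ll K^{7/3}t^{1/6}$, which implies \eqref{goal} in the present range.

\subsection{Theta sums}
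Let $G={\rm Sp}_6(\R)\ltimes\R^6$ act on the phase space of pairs $(x,\xi)\in\R^3\times\R^3$, and write $\bar g$ for the linear part of $g$. Let $\rho$ be the projective Schr\"odinger--Weil representation on $L^2(\R^3)$, see \cite{Fo}. Its operators are generated by translations, normalized linear substitutions, partial Fourier transforms and multiplication by quadratic phases.

Let $H$ be a real polynomial of degree at most $2$ on phase space, with Weyl quantization $\widehat H$. Then $e(\widehat H)$ represents the time-one map of the Hamiltonian flow of $H$, and $\rho(g)^{-1}\widehat H\rho(g)=\widehat{H\circ g}$. For a Schwartz function $f$, the map $H\mapsto e(\widehat H)f$ is smooth with values in the Schwartz space.

Put $\Theta(g,f)=\sum_{n\in\Z^3}(\rho(g)f)(n)$. Its modulus is left invariant under a subgroup $\Gamma$ of finite index in ${\rm Sp}_6(\Z)\ltimes\Z^6$, cf.\ \cite{MW}. Let $\alpha(g)$ be the number of points of $\bar g^{-1}\Z^6$ in the unit ball, so that $\alpha(gg')\ll\|\bar g'\|^6\alpha(g)$. Squaring out and applying Poisson summation gives
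\begin{equation}\label{theta}
|\Theta(g,f)|^2\le\sum_{\omega\in\bar g^{-1}\Z^6}|\langle\rho(\omega)f,f\rangle|\ll\alpha(g)
\end{equation}
for $f$ in a bounded set of Schwartz functions. Lattice vectors of length less than $1$ span an isotropic subspace. So if the shortest non-zero vector has length $\varrho$, then
\begin{equation}\label{short}
\alpha(g)\ll1+\varrho^{-3}.
\end{equation}
On a Siegel set with diagonal coordinates $a_1\gg a_2\gg a_3\gg1$ we have $\alpha\asymp a_1a_2a_3$, and the Haar density is $a_1^{-6}a_2^{-4}a_3^{-2}\,d^\times a$. Hence
\begin{equation}\label{haar}
\int_{\Gamma\backslash G}\alpha(g)^{4-\eps}\,dg<\infty.
\end{equation}

Write $x=(\tau,y)\in\R\times\R^2$, and put
$$c(x)=\tau|y|^2,\qquad S(g,w)=\Theta(g,e(c)w).$$
Let $M$ be the five-dimensional group of maps $m(x)=Ax+v$, where $A(\tau,y)=(\lambda^{-2}\tau,\lambda oy)$ with $\lambda>0$ and $o\in{\rm SO}(2)$. If $o=1$ we write $m=m_{v,\lambda}$. We embed $M$ in $G$ by
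\begin{equation}\label{M}
m(x,\xi)=\bigl(Ax+v,\ A^{-\top}\xi+\nabla^2c(v)Ax+\nabla c(v)\bigr).
\end{equation}
Then $M$ preserves the graph of $\nabla c$, and $\rho(m)(e(c)w)=e(c)\,w\circ m^{-1}$.

Let $\cP_3$ be the span of the products of two of the functions
\begin{equation}\label{gen}
1,\quad\tau,\quad y_1,\quad y_2,\quad|y|^2,\quad\tau y_1,\quad\tau y_2,
\end{equation}
taken modulo constants and normalized by $P(0)=0$. With $\zeta=y_1+iy_2$, its complexification has the basis
\begin{equation}\label{basis}
\tau^{i_1}\zeta^{i_2}\bar\zeta^{i_3},\qquad 0\le i_1,i_2,i_3\le2,\quad1\le i_1+i_2+i_3\le4.
\end{equation}
So $\dim\cP_3=22$. We write ${\rm ev}_x$ for the functional $P\mapsto P(x)$. Fix a linear map $P\mapsto H_P$ into polynomials of degree at most $2$ such that $H_P(x,\nabla c(x))=P(x)$, with $H_P=P$ for linear $P$.

A \emph{box} is a set $\sigma=m_\sigma([0,l]^3)$ with $m_\sigma=m_{v,\lambda_\sigma}$. It has volume $|\sigma|=l^3$, side $l_1=l\lambda_\sigma^{-2}$ in $\tau$, and sides $l_2=l\lambda_\sigma$ in $y$. The \emph{coordinates of $\sigma$} identify it with the unit cube, and $a\sigma$ denotes a concentric dilate. A \emph{symbol on $\sigma$} is a function supported in $\frac23\sigma$ whose $j$-th derivatives in these coordinates are $O_j(R^{2j})$. We say that $\lambda$ \emph{fits} $\sigma$ if $\lambda^{-2}\le l_1/R$ and $\lambda\le l_2/R$. Put
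$$H_{P,\sigma}=H_P(x/l,\xi/l^2)\circ m_\sigma^{-1},$$
and let $u_P=u_{P,\sigma}\in G$ be its time-one map.

\begin{lemma}\label{local}
Let $R^6\le|\sigma|\le t$, let $w$ be a symbol on $\sigma$, and let $g\in G$.

{\rm a)} If $\lambda$ fits $\sigma$, $v\in\sigma$ and $|P|\le R$, then $\alpha(gu_Pm_{v,\lambda})\asymp\alpha(gm_{v,\lambda})$ with absolute constants.

{\rm b)} We have $S(g,w)\ll\int_\sigma\alpha(gm_{v,\lambda_\sigma})^{1/2}dv$.

{\rm c)} In the coordinates of $\sigma$, let $(\chi_x)_{x\in R^{-1}\Z^3}$ be a smooth partition of unity at scale $1/R$. Let $0\le\chi\le1$ be a fixed bump function on the unit ball of $\cP_3$, equal to $1$ for $|P|\le1/2$. For fixed $\eta>0$ there are Schwartz functions $f_x$ on $\cP_3$, with Fourier support within $\eta$ of ${\rm ev}_x$, such that
$$\chi(P/R)\,\Theta\bigl(g,e(\widehat H_{P,\sigma})(e(c)w\chi_x)\bigr)=f_x(P)+O\Bigl(t^{-10}\int\alpha(gm_{v,\lambda_\sigma})\,dv\Bigr).$$
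The integral is over the $v\in\sigma$ whose coordinates are $x+O(1/R)$.
\end{lemma}

\begin{proof}
Let $v\in\sigma$ have coordinates $\tilde v$, and put $r_1=\lambda^{-2}/l_1$, $r_2=\lambda/l_2$. By \eqref{M},
$$H_{P,\sigma}\circ m_{v,\lambda}=H_P\circ m_{\tilde v,1}\circ{\rm diag}(r_1,r_2,r_2,r_2^2,r_1r_2,r_1r_2).$$
If $\lambda$ fits $\sigma$, this polynomial has constant term $P(\tilde v)$, and its other coefficients are linear in $P$ and $O(|P|/R)$. So $m_{v,\lambda}^{-1}u_Pm_{v,\lambda}$ is bounded, which gives a).

Since $l\ge R^2$, a partition of unity gives $e(c)w=\sum_v\rho(m_{v,\lambda_\sigma})\phi_v$. Here $v$ runs over $m_\sigma(\Z^3)\cap\sigma$, and the $\phi_v$ lie in a bounded set of Schwartz functions. Now b) follows from \eqref{theta}.

For c), decompose $w\chi_x$ in the same way, and note that $\lambda_\sigma$ fits $\sigma$. By the first paragraph and \eqref{theta}, the left side times $e(-P(x))$ has $j$-th derivatives in $P$ of size $O_j(R^{-j}\int\alpha\,dv)$. Its Fourier transform is therefore negligible outside a ball of radius $\eta/2$, and we truncate it smoothly.
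\end{proof}

In the next definitions, $\lambda$ runs over those powers of $2^{1/3}$ in $[1,t^{1/50}]$ that fit $\sigma$. Put
\begin{gather*}
\mu_\sigma(g)=\sum_\lambda\int_\sigma\alpha(gm_{v,\lambda})\,dv,\qquad
b_\sigma(g)=t^{-1/40}|\sigma|^{2\eps}\bigl(\mu_\sigma(g)+l_2^3\bigr),\\
W_\sigma(g)=\sum_\lambda\lambda^{-2}\int_\sigma\min\bigl(\alpha(gm_{v,\lambda}),t^{1/20}\bigr)^2dv.
\end{gather*}
Let $\sigma_0$ be the cube centred at $0$ whose side is a large constant times $F^{1/3}$. Let $w_0$ be a fixed bump function in the coordinates of $\sigma_0$, supported in $\frac23\sigma_0$ and equal to $1$ on $\frac12\sigma_0$. The key estimate, proved in Section \ref{sec3}, is the following.

\begin{prop}\label{moment}
We have
$$\int_{\Gamma\backslash G}\bigl(|S(g,w_0)|-b_{\sigma_0}(g)\bigr)_+^{40}\,W_{\sigma_0}(g)^{-8}\,dg\lle F^{12}.$$
\end{prop}

\subsection{The case $K>t^{37/100}$}
Put $\beta=t^{1/2}/K$ and $\delta=t^{-1/6}=F^{-1/2}$, so that $t^{-\eps}\le\beta\le t^{13/100}$. Let $f(X)=V(|X|/\sqrt t)e(t\log|X|)$, and let $g_0\in G$ correspond to the substitution $X=\beta zn$. Then
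$$|\mathcal S|\asymp K^{3/2}t^{-3/4}|\Theta(g_0,f)|,\qquad\bar g_0^{-1}\Z^6=\beta L\times\beta^{-1}L^*,$$
where $L^*$ is the dual lattice. Cut $f$ smoothly into $\asymp F^2$ pieces of radial size $\delta^2\sqrt t$ and angular size $\delta$. Their centres are $k_i(\sqrt t,0,0)$ with $k_i\in\R_{>0}{\rm SO}(3)$. The map $k_i$ changes the phase of $f$ only by a constant, and it acts on phase space by $(h,h^*)\mapsto(k_ih,k_i^{-\top}h^*)$.

For $X=\sqrt t(1+\delta^2r,\delta y)$ with bounded $r,y$, Taylor's formula gives
$$t\log|X|={\rm const}+\tfrac12|X|^2-F(r+\tfrac12|y|^2)^2+O(1),$$
and the error has bounded derivatives in $r,y$. Remove the factor $e(|X|^2/2)$, and integrate in $r$ against the unitary kernel $(2F)^{1/2}e(-F\tau^2-2F\tau r)$. The total phase is
$$F\tau|y|^2-F(r+\tfrac12|y|^2+\tau)^2.$$
So the result is $e(Fc(\tau,y))$ times a function with bounded derivatives, which is negligible in the Schwartz topology outside a bounded set. Finally, dilate by $F^{1/3}$. These operations together represent an element $n^{-1}\in G$. With $g_i=g_0k_in$ we obtain
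\begin{equation}\label{pieces}
K^{-3/2}\mathcal S\ll1+t^{-1/2}\sum_i|S(g_i,w_i)|,
\end{equation}
where the $w_i$ are supported in $\frac14\sigma_0$ and have bounded derivatives in the coordinates of $\sigma_0$.

Let $\mathfrak d(x,\xi)=(F^{-1/3}x,F^{-2/3}\xi)$, and write $h=(h_0,h')\in\R\times\R^2$. Following the operations above, we find $\mathfrak d\bar n^{-1}=\delta\ell$, where
\begin{equation}\label{ell}
\ell(h,h^*)=(T,Y,T^*,Y^*)=\bigl(\tfrac12(h^*-h)_0,\ \delta h',\ -(h^*+h)_0,\ \delta^{-1}(h^*-h)'\bigr).
\end{equation}

Let $M_0\subseteq M$ be given by $v\in\frac1{100}\sigma_0$ and $1\le\lambda\le1.01$. Let $\E$ denote the average over $g=g_imu_{P,\sigma_0}$, where $i$, $m\in M_0$ and $|P|\le R$ are chosen uniformly.

For $m\in M_0$ we have $|S(g_i,w_i)|=|S(g_im,w_i\circ m)|$. Expand $w_i\circ m$ as $w_0$ times a rapidly convergent Fourier series on $\sigma_0$. Each character is an operator $e(\widehat H_{P,\sigma_0})$ with $P$ linear, and the terms with $|P|>R/2$ are negligible by Lemma \ref{local}b). By Lemma \ref{local}c), the function of $P$ that arises is reproduced, up to a negligible error, by convolution with a fixed Schwartz function. Hence
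$$S(g_i,w_i)\ll\int_{|P|\le R}|S(g_imu_P,w_0)|\,dP+t^{-9}\mu_{\sigma_0}(g_im).$$
With Lemma \ref{local}a) and \eqref{pieces}, this gives
\begin{equation}\label{average}
K^{-3/2}\mathcal S\lle1+t^{-1/2}F^2\,\E\bigl(|S(g,w_0)|+b_{\sigma_0}(g)\bigr).
\end{equation}

\begin{lemma}\label{spacing}
The distribution of $\Gamma g$ has density $\lle F^{17}$ with respect to Haar measure.
\end{lemma}

\begin{proof}
Conjugation by $\mathfrak d$ multiplies Haar measure by $F^{-3}$. It takes $M_0$ to a fixed compact set, and $u_P$ to $\exp(X_P/F)$, where $P\mapsto X_P$ is a fixed linear map. The field $X_P$ is tangent to the graph of $\nabla c$ only if $P=0$. As $22+5=\dim G$, the $X_P$ form a complement to the Lie algebra of $M$. So $(m,P)\mapsto mu_P$ is injective, and $mu_P$ has density $\ll F^{22-3}$ on $G$. There are $\asymp F^2$ indices $i$. It remains to show that a point of $\Gamma\backslash G$ comes from $\lle1$ triples $(i,m,P)$. In the rest of this proof, $O(\cdot)$ may hide a factor $t^{O(\eps)}$.

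Suppose that $\gamma g_im_1u_{P_1}=g_jm_2u_{P_2}$ with $\gamma\in\Gamma$. Let $\tilde\gamma$ be the linear part of $g_0^{-1}\gamma g_0$. It preserves $\beta L\times\beta^{-1}L^*$, and
\begin{equation}\label{magic}
k_j^{-1}\tilde\gamma k_i=\ell^{-1}\bigl(\bar m+O(\delta^2)\bigr)\ell
\end{equation}
for the bounded element $m=\mathfrak dm_2m_1^{-1}\mathfrak d^{-1}$ of $M$. If $m$ has parameters $\lambda$, $o$ and $v=(\tau_0,y_0)$, then $\bar m$ sends $(T,Y,T^*,Y^*)$ to
$$\bigl(\lambda^{-2}T,\ \lambda oY,\ \lambda^2T^*+2\lambda y_0\cdot oY,\ \lambda^{-1}oY^*+2\lambda\tau_0oY+2\lambda^{-2}y_0T\bigr).$$
By \eqref{ell} we get $\tilde\gamma=O(1)$. Since $\beta\ge t^{-\eps}$, there are $O(1)$ possibilities for the first three rows of $\tilde\gamma$. Comparing all triples with a fixed one, we can thus split them into $O(1)$ classes, within each of which $\tilde\gamma$ is a shear $(h,h^*)\mapsto(h,h^*+Ch)$.

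Suppose this is so, and let $(a_0,a')$ be the first row of the $3\times3$ matrix $k_j^{-1}k_i$. Compare the coordinate $h_0=-T-T^*/2$ of the images in \eqref{magic}. This gives
$$a_0=\lambda^{-2}+O(\delta^2)=\lambda^2+O(\delta^2),\qquad a'=-\delta\lambda o^\top y_0+O(\delta^3).$$
So $a_0=1+O(\delta^2)$ and $a'=O(\delta)$, which leaves $O(1)$ values of $j$ for each $i$. We may therefore assume $i=j$. Then $a'=0$ and $y_0=O(\delta^2)$. Applying \eqref{magic} to vectors with $h^*=h$ shows that $C=O(\delta^2)$. But $C$ maps $\beta L$ into $\beta^{-1}L^*$, and $\beta^{-2}\ge t^{-26/100}$. Hence $C=0$.

Now $\bar m=1+O(\delta^2)$, which forces $v=O(\delta^2)$. So $g_0^{-1}\gamma g_0$ is a translation by a lattice vector $k_i(h,h^*)$ with $\delta\ell(h,h^*)=O(\delta^2)$. This implies $h=O(1)$ and $h^*-h=O(\delta)$. Since $\beta\delta\le1$, there are $O(1)$ such vectors.
\end{proof}

\begin{lemma}\label{cusp}
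We have $\E\,b_{\sigma_0}\lle t^{-1/40}F$ and $\E\,W_{\sigma_0}\lle F$.
\end{lemma}

\begin{proof}
By Lemma \ref{local}a) we may drop $u_P$. For $m\in M_0$, the element $mm_{v,\lambda}$ equals $m_{m(v),\lambda}$ times a bounded element. So it suffices to prove, for each $1\le\lambda\le t^{1/50}$, that $\alpha=\alpha(g_im_{v,\lambda})$ satisfies
\begin{equation}\label{alphas}
\E\,\alpha\lle1,\qquad\E\min(\alpha,t^{1/20})^2\lle\lambda^2,
\end{equation}
where the average is now over $i$ and $v=F^{1/3}(\tau_0,y_0)\in2\sigma_0$.

Put $\kappa=t^{-1/18}\lambda^2\le t^{-1/100}$ and $U=t^{2/9}\lambda$. We claim that the expected number of non-zero lattice vectors of length at most $\varrho\le1$ is
\begin{equation}\label{first}
\lle\varrho^6+\kappa\varrho^3+t^{-1/10}.
\end{equation}
The case $\varrho=1$ is the first bound in \eqref{alphas}. By \eqref{short}, the claim also shows that $\alpha\ge a$ has probability $\lle a^{-2}+\kappa/a+t^{-1/10}$, which gives the second bound.

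To prove \eqref{first}, suppose first that $k_i=1$. By \eqref{M} and \eqref{ell}, a vector $(h,h^*)\in\beta L\times\beta^{-1}L^*$ that is counted satisfies
\begin{gather*}
|(h^*-h)_0|\le2\varrho/\kappa,\qquad|h'|\le\varrho U,\qquad|(h^*+h)_0+2\delta y_0\cdot h'|\le\varrho\kappa,\\
|(h^*-h)'-2\delta^2\tau_0h'-\delta y_0(h^*-h)_0|\le\varrho/U.
\end{gather*}
In particular $h_0\ll\varrho\delta U$. Let $r=1+2\delta^2\tau_0$, and let $\nu$ be the unit vector along $(1,\delta y_0)$. Since $\delta^2U\le1$ and $\delta^3U\le\kappa$, we obtain, for some $s\ll\varrho/\kappa$,
\begin{equation}\label{cond}
|h|\ll\varrho U,\qquad h^*-rh=s\nu+O(\varrho/U),\qquad(h^*+rh)\cdot\nu\ll\varrho\kappa.
\end{equation}
For general $i$ the same holds with $r$ divided by $\|k_i\|^2$ and $\nu$ rotated by $k_i$. As $i$ and $v$ vary, $(r,\nu)$ has bounded density on a compact subset of $\R_{>0}\times S^2$. We sum the probability of \eqref{cond} over $(h,h^*)$ in three cases.

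If $h=0$, then $h^*\ll\kappa$, and the probability is $\ll(U|h^*|)^{-2}$. The total is $\ll\beta^3\kappa U^{-2}=\beta^3t^{-1/2}\le t^{-1/10}$.

If $h\ne0$ and $|h^*-rh|>r|h|/10$, then $\beta\ll|h|+|h^*|\ll|h^*-rh|\ll1/\kappa$. There are $O(\kappa^{-6})$ such vectors, each of probability $\lle U^{-2}$. The total is $\lle t^{-1/9}$.

In the remaining case $|h^*|\asymp|h|$ and $|h\cdot\nu|\le|h|/10$. For given $\nu$, the number $r$ therefore lies in an interval of length $O(\varrho/(U|h|))$. By \eqref{cond} we have $|h^*|^2-r^2|h|^2\ll|h|\varrho\kappa$, and hence
$$\Bigl(h^*+\frac{|h^*|}{|h|}h\Bigr)\cdot\nu\ll\varrho\kappa.$$
Let $\Delta\ll\varrho/\kappa$ be the distance of $h^*$ from $\R h$. The component of $\nu$ along a unit vector perpendicular to $h$ and $h^*$ is $O(\varrho/(U\Delta))$. So the probability is
\begin{equation}\label{prob}
\ll\frac{\varrho}{U|h|}\cdot\frac{\varrho\kappa}{|h|}\cdot\min\Bigl(1,\frac{\varrho}{U\Delta}\Bigr).
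\end{equation}

We count the pairs with $|h|\asymp H$ and distance at most $\Delta$. Put $\vartheta=\Delta/H$. The number of primitive vectors of $L$ or $L^*$ of length $O(B)$, within an angle $O(\vartheta)$ of a given line, is $O(1+\vartheta B^2+\vartheta^2B^3)$. The three terms correspond to the possible ranks of the lattice points in the enclosing cylinder. Write $h/\beta$ and $\beta h^*$ as multiples of primitive vectors. Let these have dyadic lengths $A\le B$ in some order, so that $AB\ll H^2$. Choosing the shorter one first, we get
$$\ll\frac{H^2}{AB}A^3(1+\vartheta B^2+\vartheta^2B^3)\ll H^3+H^4\Delta+H^4\Delta^2$$
pairs. Multiply by \eqref{prob}, and sum over dyadic $A$, $B$, $H\ll\varrho U$ and $\varrho/U\le\Delta\ll\varrho/\kappa$. The result is $\lle\kappa\varrho^3+\varrho^6$, which proves \eqref{first}.
\end{proof}

By H\"older's inequality, Proposition \ref{moment} and the last two lemmas,
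$$\E(|S|-b_{\sigma_0})_+\le\bigl(\E(|S|-b_{\sigma_0})_+^{40}W_{\sigma_0}^{-8}\bigr)^{1/40}(\E W_{\sigma_0})^{1/5}\lle F^{(17+12+8)/40}=t^{-1/40}F.$$
So \eqref{average} gives $K^{-3/2}\mathcal S\lle t^{-1/2-1/40}F^3=t^{19/40}$. This proves \eqref{goal}, and with it Theorem \ref{thm1}.

\section{Proof of Proposition \ref{moment}}\label{sec3}

\subsection{A decoupling inequality}
Besides $\cP_3$ we need the space $\cP_2$ of polynomials on $\R^2$ spanned by $\tau^iy^j$ with $i\le2$ and $1\le i+j\le4$. Modulo constants, both spaces are invariant under translations and under separate dilations of $\tau$ and $y$. From now on
$$p=40,\qquad q=40/9,\qquad\|f\|_{[b]}=\|(|f|-b)_+\|_{L^p(\cP_d)}.$$
A \emph{shape} is a pair $\s=(s_1,s_2)$ of negative powers of $2$ with $s_1\le s_2$. It defines a partition of $[0,1]^d$ into boxes $\theta$ with side $s_1$ in $\tau$ and $s_2$ in $y$. We write $|\s|$ for their volume.

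\begin{prop}\label{dec}
Let $d\in\{2,3\}$ and $\eps,s_0>0$. There are $\eta>0$ and a finite set of shapes with $s_2\le s_0$ (and $s_1=s_2$ if $d=2$) with the following property.

For finitely many $x\in[0,1]^d$, let $f_x\in L^p(\cP_d)$ have Fourier support within $\eta$ of ${\rm ev}_x$. Put $f=\sum f_x$ and $f_\theta=\sum_{x\in\theta}f_x$. Let $\mu$ be a finite measure on $[0,1]^d$, let $b_0\ge0$, and put
$$b=\mu([0,1]^d)+b_0,\qquad b(\theta)=\mu(2\theta)+b_0s_2^d.$$
Then
$$\|f\|_{[b]}\le\max_\s\ s_2^{-33/40}|\s|^{-\eps}\Bigl(\sum_{\theta\text{ of shape }\s}\|f_\theta\|^q_{[|\s|^\eps b(\theta)]}\Bigr)^{1/q}.$$
\end{prop}

Note that making the boxes thinner in $\tau$ costs almost nothing. We prove this in Section \ref{sec4}, and now deduce Proposition \ref{moment}.

\subsection{The iteration}
For a symbol $w$ on a box $\sigma$, put
$$I(\sigma,w)=\int_{\Gamma\backslash G}(|S(g,w)|-b_\sigma(g))_+^{40}W_\sigma(g)^{-8}dg,\qquad\mathcal N(\sigma,w)=\frac{I(\sigma,w)}{l_2^{33}|\sigma|^{1+50\eps}}.$$
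We must show that $\mathcal N(\sigma_0,w_0)\lle1$.

Suppose that $|\sigma|\ge R^7$ and that $\lambda_\sigma\in[1,t^{1/55}]$ is a power of $2^{1/3}$. Identify $\sigma$ with the unit cube. For each box $\theta$ of Proposition \ref{dec}, put $w_\theta=w\sum_{x\in\theta}\chi_x$. We discard $\theta$ if $w_\theta=0$. Otherwise $2\theta\subseteq\sigma$, and $w_\theta$ is supported in $\frac23(2\theta)$. Every $\lambda$ that fits $2\theta$ also fits $\sigma$, so $\sum_\theta W_{2\theta}\le8W_\sigma$ for each shape.

Fix $g$. Apply Proposition \ref{dec} to the functions $f_x$ of Lemma \ref{local}c), with
$$d\mu=C^{-1}t^{-1/40}|\sigma|^{2\eps}\sum_\lambda\alpha(gm_{v,\lambda})\,dv,\qquad b_0=C^{-1}t^{-1/40}|\sigma|^{2\eps}l_2^3.$$
Here $\lambda$ runs over the same set as in $\mu_\sigma$, and $C$ is a large absolute constant. Thus $b=b_\sigma(g)/C$. Write $u_P=u_{P,\sigma}$. By Lemma \ref{local}a), replacing $g$ by $gu_P$ with $|P|\le R$ changes $b_\sigma$, $W_\sigma$, $b_{2\theta}$ and $W_{2\theta}$ by bounded factors. Moreover $b_{2\theta}(g)\ll|\s|^{2\eps}b(\theta)$. So if $s_0$ is small, the thresholds absorb the errors in Lemma \ref{local}c), and
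\begin{align*}
\int_{|P|\le R/2}\bigl(|S(gu_P,w)|-b_\sigma(gu_P)\bigr)_+^{40}dP&\le\|f\|_{[b]}^{40},\\
\|f_\theta\|_{[|\s|^\eps b(\theta)]}^{40}&\le\int_{|P|\le R}\bigl(|S(gu_P,w_\theta)|-b_{2\theta}(gu_P)\bigr)_+^{40}dP.
\end{align*}
For any $a_\theta\ge0$, H\"older's inequality gives
$$W_\sigma^{-8}\Bigl(\sum_\theta a_\theta^{40/9}\Bigr)^9\ll\sum_\theta a_\theta^{40}W_{2\theta}^{-8}.$$
Combine these bounds, integrate over $g$, and use the right invariance of Haar measure. This yields
$$I(\sigma,w)\ll\sum_\s s_2^{-33}|\s|^{-40\eps}\sum_\theta I(2\theta,w_\theta)$$
with an absolute constant. There are at most $|\s|^{-1}$ boxes of each shape, and $\sum_\s|\s|^{10\eps}\to0$ as $s_0\to0$. So for a suitable $s_0=s_0(\eps)$,
\begin{equation}\label{step}
\mathcal N(\sigma,w)\le\max_\theta\mathcal N(2\theta,w_\theta).
\end{equation}

Starting from $(\sigma_0,w_0)$, we iterate \eqref{step} until $|\sigma|<R^7$ or $\lambda_\sigma>t^{1/55}$. This takes $O(\log t)$ steps. Each $w$ that occurs is $w_0$ times $O(\log t)$ functions bounded by $1$, whose $j$-th derivatives in the current coordinates are $O_j(R^j)$. So each $w$ is a symbol, with uniform constants. Since the set of shapes is finite, the last box has $|\sigma|\ge R^6$ and $1\le\lambda_\sigma\le t^{1/50}$.

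If $\lambda_\sigma>t^{1/55}$, then Lemma \ref{local}b) gives
$$S(g,w)\ll(|\sigma|\mu_\sigma)^{1/2}\le\lambda_\sigma^{-3/2}(\mu_\sigma+l_2^3).$$
As $3/110>1/40$, we get $|S|\le b_\sigma$, and so $\mathcal N(\sigma,w)=0$.

If $|\sigma|<R^7$, put $\alpha=\alpha(gm_\sigma)$. For $v\in\sigma$, the number $\alpha(gm_{v,\lambda_\sigma})$ differs from $\alpha$ by a factor $t^{O(\eps)}$. Hence $S(g,w)\lle\alpha^{1/2}$ and $t^{-1/40}\alpha\lle b_\sigma$. So the integrand vanishes unless $\alpha\lle t^{1/20}$, and in that case $\lambda_\sigma^{-2}\alpha^2\lle W_\sigma$. Using $l_2\ge\lambda_\sigma$ and \eqref{haar}, we find
$$\mathcal N(\sigma,w)\lle\lambda_\sigma^{16-33}\int_{\alpha\le t}\alpha^{20-16}\,dg\lle1.$$
This proves Proposition \ref{moment}.

\section{Proof of Proposition \ref{dec}}\label{sec4}

Write $\cP=\cP_d$. Let $n_j$ be the dimension of its part of degree $j$, and put $N_l=n_1+\dots+n_l$ and $n=N_4$. Then
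\begin{equation}\label{dims}
\begin{aligned}
d=3:&\quad(n_j)=(3,6,7,6),&\textstyle\sum jn_j&=60,\\
d=2:&\quad(n_j)=(2,3,3,3),&\textstyle\sum jn_j&=29.
\end{aligned}
\end{equation}
Call $g\in L^p(\cP)$ \emph{adapted} to a box $\theta$ if its Fourier support lies in
\begin{equation}\label{plank}
\{\xi\in\cP^*:\ \xi(P)\le\sup\nolimits_\theta P+{\rm osc}_\theta P\ \text{ for all }P\},
\end{equation}
where ${\rm osc}=\sup-\inf$. These sets increase with $\theta$. When a box is rescaled to the unit cube, adapted functions go to adapted functions by a linear substitution and a modulation.

\subsection{Transversality}
Let $\pi_{l,x}P$ be the part of $P(x+\cdot)$ of degrees $1,\dots,l$. The map $\pi_{l,x}$ has rank $N_l$. Call $x_1,\dots,x_J$ \emph{transversal} if
\begin{equation}\label{BL}
\frac1J\sum_i\dim\pi_{l,x_i}W\ge\frac{N_l}n\dim W
\end{equation}
for $l=1,2,3$ and all subspaces $W\subseteq\cP$.

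\begin{lemma}\label{trans}
Every Zariski dense subset of $\R^d$ contains a transversal tuple.
\end{lemma}

\begin{proof}
We may assume $W\ne0,\cP$. Take a point $x$ at which all the ranks $r_l=\dim\pi_{l,x}W$ are maximal. Let $W_j$ be the space of $j$-th Taylor terms at $x$ of the elements of $W\cap\ker\pi_{j-1,x}$. Then $\dim W_j=r_j-r_{j-1}$, where $r_0=0$. If $P_x$ is a smooth section of $W\cap\ker\pi_{j,x}$, differentiating $\pi_{j,x}P_x=0$ shows that $\partial_iW_{j+1}\subseteq W_j$. Now complexify, use the basis \eqref{basis} if $d=3$, and fix a monomial order. The leading monomials of the elements of the $W_j$ form a set that is closed under taking non-constant divisors. It has $\dim W_j$ elements of degree $j$.

There is a random chain of basis monomials of degrees $4,3,2,1$, each dividing the previous one and each uniformly distributed. For $d=2$, divide twice by $y$, and then choose symmetrically. For $d=3$, call the variables $a,b,c$ in any order. Send $a^2bc$ to $abc$ with probability $2/7$, send $a^2b$ to $a^2$ with probability $7/12$, and make all other choices symmetrically.

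It follows that $\dim W_j/n_j$ is non-increasing in $j$. It is not constant, because the $n_j$ have no common factor. Hence $nr_l\ge N_l\dim W+1$ for $l\le3$.

The rank $r_l$ is attained off the zero set of a non-zero polynomial of bounded degree. In a Zariski dense set we can choose, one at a time, $J$ points such that every such polynomial vanishes at only $O(1)$ of them. For large $J$ this gives \eqref{BL}.
\end{proof}

\subsection{The broad contribution}
Let $I_1,\dots,I_J$ be dyadic cubes in sufficiently small neighbourhoods of the points of a transversal tuple. Put $\omega_r(P)=r^{-n}(1+|P|/r)^{-n-1}$.

\begin{lemma}\label{broad}
For every large $r_0$ there is a finite set of powers of two $r\ge r_0$ with the following property. Let $\Phi\ge0$ be a function on $\cP$. Suppose that for each of these $r$ we have functions $g_\theta$, adapted to the cubes of side $1/r$, such that
$$\Phi^2\le\Bigl|\sum_{\theta\subseteq I_i}g_\theta\Bigr|^2*\omega_1\qquad(1\le i\le J).$$
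Then $\|\Phi\|_p\ll\max_rr^{33/40+\eps}(\sum_\theta\|g_\theta\|_p^q)^{1/q}$, with a constant independent of $r_0$.
\end{lemma}

\begin{proof}
We first recall ball inflation. Let $g_\theta$ be adapted to cubes of side $1/s$, let $a\ge1$ and $c_\theta\ge0$, and put
$$\mathcal G_\Lambda=\prod_i\Bigl(\sum_{\theta\subseteq I_i}c_\theta|g_\theta|^a*\omega_\Lambda\Bigr)^{1/J}.$$
For $l\le3$ and any cube $B\subseteq\cP$ of side $s^{l+1}$, we claim that
\begin{equation}\label{infl}
\frac1{|B|}\int_B\mathcal G_{s^l}^{\,n/N_l}\ll s^\eps\inf_B\mathcal G_{s^{l+1}}^{\,n/N_l}.
\end{equation}
Let $x$ be the centre of $\theta$. Along $\ker\pi_{l,x}$, the Fourier support of $g_\theta$ has diameter $O(s^{-l-1})$. So $|g_\theta|^a$ is dominated by its convolution with a weight at scale $s^{l+1}$ on that subspace, decaying like a large power. Therefore $|g_\theta|^a*\omega_{s^l}$ is dominated on $B$ by a positive combination of indicator functions of $s^l$-neighbourhoods of translates of $\ker\pi_{l,x}$. The mean of this combination over $2B$ is $\ll\inf_B|g_\theta|^a*\omega_{s^{l+1}}$.

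By \eqref{BL} and the criterion of \cite{BCCT}, the Brascamp--Lieb constant of the maps $\pi_{l,x_i}$ with exponents $n/(JN_l)$ is finite. In this situation \cite[Theorem 1.2]{BBFL} states that
$$\int_{[-1,1]^n}\prod_i\Bigl(\sum_{T\in\mathbb T_i}1_T\Bigr)^{n/(JN_l)}\ll s^{\eps-n}\prod_i(\#\mathbb T_i)^{n/(JN_l)},$$
where $\mathbb T_i$ is any finite family of $1/s$-neighbourhoods of affine subspaces whose directions are close to $\ker\pi_{l,x_i}$. Weights can be inserted by repetition, and rescaling gives \eqref{infl}.

We may assume that $\Phi$ is non-zero, has bounded support, and is constant on unit cubes. Let $\E$ now be the expectation for the density $\varpi=\Phi^p/\|\Phi\|_p^p$. Let $\varpi_s$ be the average of $\varpi$ on dyadic cubes of side $s$, and put
$$\cH(s)=\E\log(\varpi/\varpi_s)=n\,\psi(s)\log s.$$
Then $0\le\psi\le1$. Below we suppress errors $O(\eps\log r)+O_\eps(1)$. The function $\mathcal G_\Lambda$ varies by a bounded factor on cubes of side $\Lambda$. So by \eqref{infl}, the expectation of $(\mathcal G_{s^l}/\mathcal G_{s^{l+1}})^{n/N_l}\varpi_{s^{l+1}}/\varpi_{s^l}$ is $O(s^\eps)$. Jensen's inequality gives
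\begin{equation}\label{gibbs}
\E\log\mathcal G_{s^l}\le\E\log\mathcal G_{s^{l+1}}+\frac{N_l}n\bigl(\cH(s^{l+1})-\cH(s^l)\bigr).
\end{equation}

We now choose $r$. Assume that $r_0$ is a power of two, fix $i_0$ with $2^{-i_0}\le\eps$, and start with $r=r_0^{2^{i_0}}$. If $\psi(r^j)<\psi(r)-\eps$ for some $j\le4$, replace $r$ by $r^j$. After at most $1/\eps$ steps we reach an $r$, in a finite set independent of $\Phi$, such that
\begin{equation}\label{choice}
\psi(r^j)\ge\psi(r)-\eps\qquad(j\le4).
\end{equation}
We use only the functions $g_\theta$ of this level, normalized by $\sum\|g_\theta\|_p^q=1$.

Let $\mathcal G^{(2)}$ be $\mathcal G_r$ with $a=2$ and $c_\theta=1$. Group the $g_\theta$ into cubes of side $1/s$, for $s=r^{2^{-i_0}},\dots,r^{1/4},r^{1/2}$. At the first of these levels, the hypothesis and Cauchy--Schwarz give $\Phi^2\le r^{O(\eps)}\mathcal G_s$. At each level, apply \eqref{gibbs} with $l=1$ to pass from $\omega_s$ to $\omega_{s^2}$. Then use $L^2$-orthogonality to pass to cubes of side $1/s^2$. This is allowed because the $s^{-2}$-neighbourhoods of their sets \eqref{plank} have bounded overlap, as one sees from linear $P$. Since $N_1=d$, we obtain
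\begin{equation}\label{e1}
2\,\E\log\Phi\le\E\log\mathcal G^{(2)}+\frac dn\cH(r).
\end{equation}

Now take $a=p$ and $c_\theta=\|g_\theta\|_p^{q-p}$, omitting the terms with $g_\theta=0$. H\"older's inequality gives
\begin{equation}\label{e2}
(\mathcal G^{(2)})^{p/2}\ll r^{dp(1/2-1/q)}\mathcal G_r=r^{11d}\mathcal G_r,
\end{equation}
and also $\int\mathcal G_{r^4}\ll1$. By Jensen's inequality, the latter implies
$$\E\log\mathcal G_{r^4}\le\E\log\varpi_{r^4}=p\,\E\log\Phi-p\log\|\Phi\|_p-\cH(r^4).$$
Adding \eqref{gibbs} for $s=r$ and $l=1,2,3$, we get
\begin{equation}\label{e3}
\E\log\mathcal G_r\le p\,\E\log\Phi-p\log\|\Phi\|_p-\sum_{j=1}^4\frac{n_j}n\cH(r^j).
\end{equation}
When we combine \eqref{e1}--\eqref{e3}, the term $\E\log\Phi$ cancels, and
$$p\log\|\Phi\|_p\le\Bigl(11d+20d\,\psi(r)-\sum_jjn_j\psi(r^j)\Bigr)\log r.$$
By \eqref{choice} and \eqref{dims}, the bracket is at most $33+O(\eps)$ for $d=3$. For $d=2$ it is at most $22+11\psi(r)+O(\eps)\le33+O(\eps)$. The lemma follows on renaming $\eps$.
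\end{proof}

\subsection{The narrow contribution}
The next lemma for $d=3$ uses Proposition \ref{dec} for $d=2$. So the rest of the argument is to be read first for $d=2$, and then for $d=3$.

\begin{lemma}\label{narrow}
Let $\mathcal Z$ be the zero set in $[0,1]^d$ of a non-zero polynomial. Some neighbourhood of $\mathcal Z$ in $[0,1]^d$ can be partitioned into at most two families $\mathcal B$ of boxes with the following properties. Each family has a single shape $\s$ with $s_2\le s_0$ (and $s_1=s_2$ if $d=2$). It satisfies $s_2^d\,\#\mathcal B\le|\s|^{-\eps/2}$, and for all adapted $g_\theta$ we have
$$\Bigl\|\sum_{\theta\in\mathcal B}g_\theta\Bigr\|_p\le s_2^{-33/40}|\s|^{-\eps/2}\Bigl(\sum_{\theta\in\mathcal B}\|g_\theta\|_p^q\Bigr)^{1/q}.$$
\end{lemma}

\begin{proof}
For $d=2$, take the $O_{\mathcal Z}(1/s)$ squares of a small side $s$ within distance $s$ of $\mathcal Z$. H\"older's inequality gives the constant $O_{\mathcal Z}(s^{-31/40})$.

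Let $d=3$, and let $\nu_0=(1,0,0)$. For a unit vector $\nu\ne\pm\nu_0$, let $D_\nu(\delta)$ be the best constant in
$$\Bigl\|\sum g_\theta\Bigr\|_p\le D_\nu(\delta)\Bigl(\sum\|g_\theta\|_p^q\Bigr)^{1/q}$$
for functions adapted to dyadic cubes of side $\delta$ within $10\delta$ of a plane normal to $\nu$. (From here on $\delta$ is a free parameter.) We claim that for every $\eps'>0$,
\begin{equation}\label{plane}
D_\nu(\delta)\ll_{\nu,\eps'}\delta^{-33/40-3\eps'}.
\end{equation}
After a translation and a rotation in $y$, the plane is $y_2=a\tau$. On it we have $y_1^2=|y|^2-a\tau y_2$. So the span of the restrictions of \eqref{gen} contains $1,\tau,y_1,y_1^2,\tau y_1$, whose products span $\cP_2$. Choose a linear lift of $\cP_2$ to $\cP_3$, with coordinates scaled so that the relevant part of the plane lies in $[0,1]^2$. On each coset of this lift, after a common modulation, each $g_\theta$ has Fourier support within $O_\nu(\delta)$ of ${\rm ev}_x$, where $x$ is a point of the plane near $\theta$. For small $\delta$, apply Proposition \ref{dec} with $d=2$ and $b=0$, and integrate over the cosets using Minkowski's inequality. A square of side $s$ corresponds to $O_\nu(1)$ cubes of side $s$, which we rescale. If the permitted $s$ are small enough, we obtain
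$$D_\nu(\delta)\le\max_ss^{-33/40-3\eps'}D_\nu(\delta/s),$$
with $s$ in a fixed finite set. Iteration gives \eqref{plane}.

Now partition $\mathcal Z$ into finitely many semialgebraic $C^1$ manifolds of dimension at most $2$. Let $\mathcal Z(\nu,a)$ be the set of points at which $|\nu\cdot v|\le a|v|$ for all tangent vectors $v$. A semialgebraic set of bounded complexity in a cube of side $s$ has $O(1)$ components, and any two points of a component are joined in it by a curve of length $O(s)$, see \cite[Chapter 4]{YC}. Applying this to each manifold, we find that
\begin{equation}\label{flat}
\begin{gathered}
\text{in any cube of side $s$, the set $\mathcal Z(\nu,a)$ lies}\\
\text{within $as$ of $O_{\mathcal Z}(1)$ planes normal to $\nu$.}
\end{gathered}
\end{equation}

Fix a dyadic $s_2\le s_0$. By \eqref{flat}, a neighbourhood of the closure of $\mathcal Z(\nu_0,s_1)$ is covered by $O_{\mathcal Z,s_2}(1)$ boxes of shape $(s_1,s_2)$. For small $s_1$ these satisfy both requirements trivially. They form the first family.

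Every other point of $\mathcal Z$ has a normal $\nu$ in the compact set defined by $|\nu\pm\nu_0|\ge s_1$. For each such $\nu$, use \eqref{plane} to choose a dyadic $a_\nu$ with $C_{\mathcal Z}D_\nu(a_\nu)\le a_\nu^{-33/40-\eps}$, where $C_{\mathcal Z}$ is large. Finitely many of the sets $\mathcal Z(\nu,a_\nu)$ cover these points. Consider the cubes of side $\delta$ within $\delta$ of one of these sets. By \eqref{flat} and rescaling, we can decouple them successively at the scales $a_\nu,a_\nu^2,\dots$, at a cost of $a_\nu^{-33/40-\eps}$ for each step. The total cost is $O(\delta^{-33/40-\eps})$. For the second family, take all these cubes that are not inside a box of the first family, with $\delta$ small. The implied constants are absorbed because $|\s|^{-\eps/2}=\delta^{-3\eps/2}$.
\end{proof}

\subsection{Completion of the proof}
For each box $\theta$, choose a kernel $\phi_\theta$ whose Fourier transform is supported in the interior of \eqref{plank} and equals $1$ near $\{{\rm ev}_x:x\in\bar\theta\}$. By rescaling we may take $\|\phi_\theta\|_1=C_0$ independent of $\theta$. Decrease $s_0$ so that $C_0\sum|\s|^{\eps/4}\le1/200$, where the sum is over all shapes with $s_2\le s_0$.

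We choose $\eta$ last, so that $f_\theta=f_\theta*\phi_\theta$ for the finitely many boxes that occur. Let $g_\theta$ be the convolution of $\phi_\theta$ with $(|f_\theta|-|\s|^\eps b(\theta))_+\,{\rm sgn}f_\theta$. Then $g_\theta$ is adapted to $\theta$, and
\begin{equation}\label{g}
|f_\theta-g_\theta|\le C_0|\s|^\eps b(\theta),\qquad\|g_\theta\|_p\le C_0\|f_\theta\|_{[|\s|^\eps b(\theta)]}.
\end{equation}

By Lemma \ref{trans}, a non-empty compact subset of $[0,1]^d$ either lies in some $\mathcal Z$ or contains a transversal tuple. The space of these subsets is compact in the Hausdorff metric. Hence there are finitely many neighbourhoods from Lemma \ref{narrow}, and a large power of two $K_0$, with the following properties. Each of the neighbourhoods is a union of cubes of side $1/K_0$. Every non-empty family of such cubes either lies in one of the neighbourhoods, or contains cubes $I_1,\dots,I_J$ to which Lemma \ref{broad} applies.

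Fix a Schwartz function $\varphi\ge0$ on $\cP$ with $\|\varphi\|_p=1$, and let $\varphi_P=\varphi(\cdot-P)$. Take its Fourier support so small that $\varphi_Pg_\theta$ is still adapted to $\theta$, for all boxes of these neighbourhoods. For cubes $I$ of side $1/K_0$, put
$$\Phi(P)=\|(|f|-b)_+\varphi_P\|_p,\qquad a_I(P)=\|(|f_I|-b(I)/20)_+\varphi_P\|_p.$$
Then $\|\Phi\|_p=\|f\|_{[b]}$. Since $\sum_Ib(I)\le8b$, we have $\Phi\le\sum_Ia_I$. For the cubes $\theta\subseteq I$ of any dyadic side $1/r\le1/K_0$, we have $\sum b(\theta)\le8b(I)$. So \eqref{g} gives
\begin{equation}\label{aI}
a_I(P)\le\Bigl\|\varphi_P\sum_{\theta\subseteq I}g_\theta\Bigr\|_p.
\end{equation}
For each $P$, consider the family of cubes $I$ with $a_I(P)\ge K_0^{-d}\max_{I'}a_{I'}(P)$.

Suppose first that this family lies in one of the neighbourhoods. Replacing $f_\theta$ by $g_\theta$ in one of its two families $\mathcal B$ causes an error of at most $8C_0|\s|^{\eps/2}b\le b/4$. The cubes outside the neighbourhood have $\sum b(I)/20\le b/2$. Hence
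$$\Phi(P)\le\sum_{\mathcal B}\Bigl\|\varphi_P\sum_{\theta\in\mathcal B}g_\theta\Bigr\|_p+\max_Ia_I(P)\le3\sum_\s s_2^{-33/40}|\s|^{-\eps/2}\Bigl(\sum_\theta\|\varphi_Pg_\theta\|_p^q\Bigr)^{1/q},$$
by Lemma \ref{narrow} and by \eqref{aI} with $r=K_0$. The last sum is over all shapes introduced so far. By Minkowski's inequality, \eqref{g} and the choice of $s_0$, the $L^p$-norm of $\Phi$ over these $P$ is at most half of the bound claimed in Proposition \ref{dec}.

For every other $P$, there is one of finitely many tuples $I_1,\dots,I_J$ such that $\Phi(P)\le K_0^{2d}a_{I_i}(P)$ for all $i$. By \eqref{aI} and Bernstein's inequality,
$$\Phi(P)^2\ll\Bigl(\Bigl|\sum_{\theta\subseteq I_i}g_\theta\Bigr|^2*\omega_1\Bigr)(P)$$
at every level $r\ge K_0$, with a constant independent of $r$. By Lemma \ref{broad}, the $L^p$-norm of $\Phi$ over these $P$ is
$$\ll\max_rr^{33/40+\eps}\Bigl(\sum_\theta\|g_\theta\|_p^q\Bigr)^{1/q}.$$
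For these cubes $|\s|^{-\eps}=r^{d\eps}$. So if $r_0$ is large, this is at most the other half of the claimed bound. The proof of Proposition \ref{dec} is complete.

\begin{thebibliography}{BHMM}

\bibitem[BaH]{BaH} J. Bajpai, K. Holm, \emph{Spectral $L^2$-bounds on Eisenstein series and Diophantine properties of quadratic forms}, arXiv:2610.37420.

\bibitem[BeH]{BeH} T. B\'enard, W. He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, preprint, 2024.

\bibitem[BBFL]{BBFL} J. Bennett, N. Bez, T. Flock, S. Lee, \emph{Stability of the Brascamp--Lieb constant and applications}, Amer. J. Math. \textbf{140} (2018), 543--569.

\bibitem[BCCT]{BCCT} J. Bennett, A. Carbery, M. Christ, T. Tao, \emph{The Brascamp--Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. \textbf{17} (2008), 1343--1415.

\bibitem[Bl]{Bl} V. Blomer, \emph{Epstein zeta-functions, subconvexity, and the purity conjecture}, J. Inst. Math. Jussieu \textbf{19} (2020), 581--596.

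\bibitem[BHMM]{BHMM} V. Blomer, G. Harcos, P. Maga, D. Mili\'cevi\'c, \emph{The non-spherical sup-norm problem for ${\rm GL}(n)$ and generalized spherical functions}, arXiv:2609.19121.

\bibitem[BI]{BI} E. Bombieri, H. Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa \textbf{13} (1986), 449--472.

\bibitem[Bo]{Bo} J. Bourgain, \emph{Decoupling, exponential sums and the Riemann zeta function}, J. Amer. Math. Soc. \textbf{30} (2017), 205--224.

\bibitem[BDG]{BDG} J. Bourgain, C. Demeter, L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. \textbf{184} (2016), 633--682.

\bibitem[BG]{BG} J. Bourgain, L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

\bibitem[Fo]{Fo} G. Folland, \emph{Harmonic analysis in phase space}, Princeton University Press, 1989.

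\bibitem[G\"o]{Go} F. G\"otze, \emph{Lattice point problems and values of quadratic forms}, Invent. Math. \textbf{157} (2004), 195--226.

\bibitem[Gu]{Gu} J. Guo, \emph{On lattice points in large convex bodies}, Acta Arith. \textbf{151} (2012), 83--108.

\bibitem[GZ]{GZ} S. Guo, R. Zhang, \emph{On integer solutions of Parsell--Vinogradov systems}, Invent. Math. \textbf{218} (2019), 1--81.

\bibitem[GZK]{GZK} S. Guo, P. Zorin-Kranich, \emph{Decoupling for moment manifolds associated to Arkhipov--Chubarikov--Karatsuba systems}, Adv. Math. \textbf{360} (2020), 106889.

\bibitem[KKL]{KKL} D. Kelmer, A. Kontorovich, C. Lutsko, \emph{Norm bounds on Eisenstein series}, arXiv:2305.15162.

\bibitem[MW]{MW} J. Marklof, M. Welsh, \emph{Bounds for theta sums in higher rank. I}, J. Anal. Math. \textbf{150} (2023), 325--358.

\bibitem[No]{No} A. Nordentoft, \emph{Hybrid subconvexity for class group $L$-functions and uniform sup norm bounds of Eisenstein series}, arXiv:1903.03932.

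\bibitem[PS]{PS} M. Pramanik, A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. \textbf{129} (2007), 61--103.

\bibitem[YC]{YC} Y. Yomdin, G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
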